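\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sk}{\operatorname{sk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Topological and PL embeddings of $2$-complexes in $\R^4$]{A $2$-complex which embeds in $\R^4$ topologically but not piecewise linearly}
\author{Claude}
\date{Autonomous unpublished manuscript}

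\begin{abstract}
We construct a finite $2$-dimensional simplicial complex which has a topological embedding into $\R^4$ but no piecewise linear one. Combined with classical theorems, this shows that the two notions of embeddability agree for $k$-complexes in $\R^d$ exactly when $d\le 3$ or $k\le d-3$. The obstruction uses linking classes and their products, which also underlie the first two configuration space obstructions of Arone and Krushkal. For our complex they determine a power series of higher-order linking invariants. The series is algebraic and lies on a curve of genus two, while a piecewise linear embedding would give a rational parametrization of that curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite simplicial complex. A \emph{topological embedding} of $K$ into $\R^d$ is an injective continuous map. It is a \emph{PL embedding} if it is linear on the simplices of some subdivision. In this paper we show that for $2$-complexes in $\R^4$, the existence of the first does not imply the existence of the second.

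\begin{theorem}\label{thm:main}
There is a finite $2$-dimensional simplicial complex $K$ which embeds in $\R^4$ topologically but not piecewise linearly. More precisely, $K$ contains a circle $c$ with the following properties.
\begin{enumerate}
\item There is a topological embedding $f\colon K\to\R^4$ such that $f(K\setminus c)$ is a subpolyhedron of $\R^4\setminus f(c)$.
\item No topological embedding $f\colon K\to \R^4$ is PL near $c$, with respect to any PL manifold structure on a neighborhood of $f(c)$.
\end{enumerate}
\end{theorem}

By (2), $K$ does not PL embed in an exotic $\R^4$ either.

\begin{remark}
Work of Giffen, Eaton--Pixley--Venema and Matsumoto in the 1970s showed that a \emph{given} topological embedding in codimension two may have no PL approximation; see \cite{Mat, DV}. The spaces in those examples, such as the torus, do have other PL embeddings. Theorem~\ref{thm:main} has to exclude all PL embeddings, so the obstruction must be carried by the abstract complex.
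\end{remark}

The complex is easy to describe. Let $T$ be the cone on three points. We take the $2$-skeleton of a suitable triangulation of $S^2\times D^2$ and attach $T\times S^1$ along a three-component link $J\subset S^2\times S^1$. The circle $c$ is the triple line of $T\times S^1$. Each component of $J$ goes around $S^1$ once homologically, and this is all that Giffen's shift-spinning construction needs to produce a topological embedding. A PL embedding would produce a second link around $c$, whose components go around once \emph{geometrically}. The proof consists of comparing these two links.

\subsection{Topological and PL embeddability in other dimensions}

We say that \emph{the two notions agree} for $(k,d)$, where $k\le d$, if every finite complex of dimension at most $k$ which embeds topologically in $\R^d$ also embeds piecewise linearly. The problem of comparing them is discussed in \cite[Section 2]{MTW}. The known facts are collected in the next statement.

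\begin{theorem}\label{thm:classical}
The two notions agree if $d\le3$ or $k\le d-3$. They do not agree if $d\ge4$ and $k\ge d-1$.
\end{theorem}

The case $d\le 2$ is classical. The case $d=3$ rests on Bing's approximation theorem \cite{Bing}; see \cite{MSTW}. Codimension at least three is a theorem of Bryant \cite{Bryant}. For the last assertion, the Poincar\'e homology sphere embeds topologically in $\R^4$ by Freedman's work \cite{Freedman} and does not PL embed by Rochlin's theorem, and one takes cones to increase $d$. This leaves codimension two, beginning with $2$-complexes in $\R^4$. To our knowledge that case has remained open. Theorem~\ref{thm:main} settles it and completes the list.

\begin{corollary}\label{cor:all}
The two notions agree for $(k,d)$ if and only if $d\le3$ or $k\le d-3$.
\end{corollary}

\subsection{From linking classes to a power series}

Our argument has a parallel in the obstruction theory of Arone and Krushkal \cite{AK}. Two-point configurations in $\R^4$ record linking numbers and lead to van Kampen's obstruction. Three-point configurations, together with the maps that forget a point, constrain the \emph{products} of linking classes, and each further point gives a constraint of higher order. In \cite[Section 6]{AK} this is applied to the complex of Freedman, Krushkal and Teichner \cite{FKT}. There van Kampen's argument makes two linking numbers odd. As a result the linking classes of two disjoint $2$-spheres have non-zero product on a torus, and the Arnold relation forbids this.

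Our proof has two similar steps, with $2$-cycles that touch each other. Tori with non-zero products are then allowed, but in our complex they span the entire second homology of the complement of the cycles. This leaves no freedom at any higher order. We carry out the passage to higher orders with twisted coefficients in $\C[x]/(x^n)$, and obtain a single power series $w(x)$. Each of its truncations is governed by homological arguments, which apply to all topological embeddings. The PL hypothesis enters through a property of the whole series: $w$ must be a rational function of $e^{x/m}$ for some $m$. In our example
\[
w^3e^{2x}-(w+1)^2(w-1)e^x-1=0,
\]
and this equation defines a curve of genus two.

Rationality of a series of linking invariants has been used to detect wildness before, in Melikhov's work on wild links in $S^3$ \cite{Mel}. The rationality needed here is that of the Gassner representation of string links \cite{KLW}.

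\begin{remark}
A topological embedding gives compatible points in all stages of the tower of \cite{AK}. So for the complex of Theorem~\ref{thm:main} all the obstructions $\mathcal O_n(K)$ of that paper vanish, for a compatible sequence of choices. More generally, no condition satisfied by all topologically embeddable $2$-complexes can be sufficient for PL embeddability in $\R^4$.
\end{remark}

\subsection{Outline of the paper}

Section~\ref{sec:linking} contains two lemmas on linking and twisted homology. Section~\ref{sec:complex} associates a complex $K_J$ to a link $J$ and embeds it topologically. The obstruction to a PL embedding, Theorem~\ref{thm:obstruction}, is established in Section~\ref{sec:obstruction}. Section~\ref{sec:example} exhibits a link for which it is non-trivial and finishes the proofs of the results above. Some open problems are listed in Section~\ref{sec:questions}.

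\section{Linking numbers and resonant characters}\label{sec:linking}

In Section~\ref{sub:vk} we recall how a subcomplex can force a linking number to be odd. Section~\ref{sub:res} explains how information about $H_1$ and $H_2$ propagates to all orders. Since a $2$-complex cannot fill $S^4$, we pass freely between embeddings in $\R^4$ and in $S^4$.

\subsection{Odd linking numbers}\label{sub:vk}

Label the vertices of the $6$-simplex $\Delta^6$ by $1,\dots,7$. We use the following theorem of van Kampen \cite{vK}, see also \cite{FKT}: for a general position PL map $g\colon\sk^2\Delta^6\to\R^4$, the number of points in $g(\sigma)\cap g(\tau)$, summed over all unordered pairs of disjoint triangles $\sigma,\tau$, is odd.

\begin{notation}\label{not:gadget}
Let $\Omega$ be the $4$-ball $7*\partial[123]*\partial[456]$, and let $G$ be its $2$-skeleton. Thus $G$ is $\sk^2\Delta^6$ with the interiors of $[123]$ and $[456]$ removed. It contains the disks
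\[
\delta'=7*\partial[123],\qquad \delta''=7*\partial[456].
\]
Place the vertex $7$ at the origin of $\R^2\times\R^2$, and the two triangles around the origin in the two factors. This identifies $(\Omega,\delta',\delta'')$ with a neighborhood of a transverse intersection point of two surfaces.
\end{notation}

The next statement is a variant of \cite[Lemma 6]{FKT}.

\begin{lemma}\label{lem:odd}
Let $K$ be a compact polyhedron containing $G$. Let $\Sigma=\delta''+C$ be a mod $2$ PL $2$-cycle in $K$, where the support of $C$ meets $G$ only in $\partial[456]$. For every topological embedding $f\colon K\to\R^4$, the linking number of $f(\partial[123])$ and $f(\Sigma)$ is odd.
\end{lemma}

\begin{proof}
Approximate $f$ by a general position PL map $g$. If the approximation is close enough, the linking number is unchanged, disjoint simplices of $G$ have disjoint images, and $g(C)\cap g(\delta')=\emptyset$. Span $g(\partial[123])$ and $g(\partial[456])$ by singular disks $X'$ and $X''$ in general position. The triangles disjoint from $[123]$ are $[456]$ and those of $\delta''$, and symmetrically for $[456]$. So van Kampen's theorem reads
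\[
X'\cdot X''+X'\cdot g(\delta'')+g(\delta')\cdot X''\equiv1\pmod 2.
\]
The mod $2$ cycles $X'+g(\delta')$ and $X''+g(C)$ have zero intersection number in $\R^4$, hence
\[
X'\cdot X''+X'\cdot g(C)+g(\delta')\cdot X''\equiv0\pmod 2.
\]
The sum of the two congruences is $X'\cdot g(\Sigma)\equiv1$.
\end{proof}

\subsection{From the second order to all orders}\label{sub:res}

Let $R=\C[[x]]$, $R_n=R/(x^n)$ and $F=\C((x))$. A \emph{character} of a path-connected space $Y$ will mean a homomorphism
\[
\chi\colon H_1(Y;\Z)\longrightarrow 1+xR .
\]
The multiplicative group $1+xR$ is uniquely divisible, so a character is the same as a homomorphism defined on $H_1(Y;\Q)$. A character makes $R$, $R_n$ and $F$ into local systems, denoted by a superscript $\chi$.

\begin{definition}
A character $\chi$ of $Y$ is \emph{resonant} if $\dim_\C H_1(Y;R_n^\chi)$ is unbounded as $n\to\infty$.
\end{definition}

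Part (2) of the following lemma is a linear version of Stallings' theorem \cite{Stallings}. It has no finiteness hypothesis, so it applies to complements of wild sets.

\begin{lemma}\label{lem:transfer}
\begin{enumerate}
\item A character $\chi$ of a finite connected complex $X$ is resonant if and only if $H_1(X;F^\chi)\ne0$.
\item Let $X\to Y$ be a map of path-connected spaces which is bijective on $H_1(-;\Q)$ and surjective on $H_2(-;\Q)$. Then pullback is a bijection on characters, and a character of $Y$ is resonant if and only if its pullback is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The modules $H_i(X;R^\chi)$ are finitely generated over the principal ideal domain $R$. By the universal coefficient theorem, $\dim_\C H_1(X;R_n^\chi)$ differs from $n\dim_FH_1(X;F^\chi)$ by a bounded amount.

(2) The first assertion is clear. Replacing $Y$ with the mapping cylinder, we have $H_i(Y,X;\C)=0$ for $i\le2$. The powers of $x$ give a finite filtration of $R_n^\chi$ whose quotients are the constant system $\C$. Hence $H_i(Y,X;R_n^\chi)=0$ for $i\le 2$, and $H_1(X;R_n^\chi)\cong H_1(Y;R_n^\chi)$ for all $n$.
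\end{proof}

\section{The complexes and their topological embeddings}\label{sec:complex}

We first define the complex $K_J$ and name the subcomplexes used later. The topological embedding is constructed in Section~\ref{sub:spin}. Throughout, $M=S^2\times S^1$ and $S^1=\R/\Z$.

\subsection{The complex associated with a link}

\begin{definition}
A \emph{three-strand link} is an oriented PL link $J=J_1\cup J_2\cup J_3$ in $M$, each component of which is homologous to $\mathrm{pt}\times S^1$.
\end{definition}

Let $\nu_i$ be a thin regular neighborhood of $J_i$, let $\mu_i\subset\partial\nu_i$ be the oriented meridian, and let $E_J$ be the exterior of $J$. The exact sequence of the pair $(M,E_J)$ shows that
\begin{equation}\label{eq:meridians}
\mu_1+\mu_2+\mu_3=0\quad\text{in }H_1(E_J;\Z).
\end{equation}
It also shows that $H_1(E_J;\Z)$ is free with basis $\mu_1,\mu_2,\lambda$, where $\lambda\subset E_J$ is any loop of degree one over $S^1$.

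Decompose the $4$-sphere as $S^4=V\cup W$, where
\[
V=D^3\times S^1,\qquad W=\big(M\times[-1,1]\big)\cup\big(S^2\times D^2\big).
\]
Here $M\times\{-1\}$ is glued to $\partial V$, and $M\times\{1\}$ to $\partial(S^2\times D^2)$.

\begin{construction}\label{con:K}
The projection of $J$ to $S^2$ is not onto. So we can choose a PL disk $D_+\subset S^2$ with all $\nu_i\subset \operatorname{int}D_+\times S^1$, and a point $y_0\in S^2\setminus D_+$. Regard $D_+\times D^2$ as a product of two squares, with center $o$. Consider the following subpolyhedra of $W$.
\begin{itemize}
\item The sphere $S=S^2\times\{0\}\subset S^2\times D^2$. It passes through $o$.
\item For $i=1,2,3$, the disk $D_i^\circ$ formed by $J_i\times[-1,1]$ and the cone from $o$ on $J_i\times\{1\}$. These disks meet each other and $S$ only at $o$.
\item The disk $\Delta_0=\{y_0\}\times\big((S^1\times[0,1])\cup D^2\big)$. It meets $S$ transversely in one point. Its boundary is the loop $\lambda=\{y_0\}\times S^1$ in $E_J\times\{0\}$.
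\item A meridian disk $\Delta_1$ of $\nu_1\times\{0\}$. It meets $D_1^\circ$ transversely in one point, and its boundary is $\mu_1$.
\item For $j=0,1$, a copy $G_j$ of $G$ in a small ball around the intersection point on $\Delta_j$. It is placed as in Notation~\ref{not:gadget}, with $\delta'$ in $\Delta_j$ and $\delta''$ in the other sheet.
\end{itemize}
Triangulate $W$ so that all of these, as well as $J\times\{-1\}$, $E_J\times\{0\}$ and $\nu_i\times\{0\}$, are subcomplexes. Define
\[
K_J=\sk^2W\,\cup\,(T\times S^1),
\]
where the three boundary circles of $T\times S^1$ are identified with the circles $J_i\times\{-1\}$ by orientation-preserving PL homeomorphisms. This is a compact $2$-dimensional polyhedron, and we fix a triangulation of it.
\end{construction}

\begin{notation}\label{not:AB}
Let $c\subset T\times S^1$ be the triple line. Let $D_i$ be the union of $D_i^\circ$ with the $i$-th annulus of $T\times S^1$; it is a disk, oriented so that $\partial D_i=c$. Put
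\[
A=D_1\cup D_2\cup D_3\cup S,\qquad B=\sk^2(E_J\times\{0\}).
\]
These are disjoint subcomplexes of $K_J$. The complex $B$ contains the tori $\partial\nu_i\times\{0\}$, and has the same $H_1$ as $E_J$ for every local system on $E_J$.
\end{notation}

\subsection{Shift spinning}\label{sub:spin}

The following proof applies Giffen's construction to the three components of $J$ at once. See \cite{Mat, AG} for accounts and variants of that construction.

\begin{proposition}\label{prop:top}
For every three-strand link $J$, the inclusion $\sk^2W\subset S^4$ extends to a topological embedding $f\colon K_J\to S^4$ such that $f(K_J\setminus c)$ is a subpolyhedron of $S^4\setminus f(c)$.
\end{proposition}

\begin{proof}
Let $c_0=\{0\}\times S^1$ be the core of $V$. Choose a PL homeomorphism $\rho\colon S^2\times[0,\infty)\to D^3\setminus\{0\}$ with $\rho(y,0)=y$. Then
\[
\Psi\colon M\times[0,\infty)\longrightarrow V\setminus c_0,\qquad \Psi(y,\theta,s)=\big(\rho(y,s),\,\theta+s\big)
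\]
is a PL homeomorphism. We claim that $Z_i=\Psi(J_i\times[0,\infty))\cup c_0$ is a closed annulus with boundary $J_i\cup c_0$.

Since $J_i$ has degree one, it has a PL parametrization $a\mapsto(y_i(a),a+h_i(a))$, where $a\in\R/\Z$ and $h_i\colon\R/\Z\to\R$. Introduce new coordinates on the cylinder $\R/\Z\times\R$ by
\[
\varphi=a+h_i(a)+s,\qquad r=s+h_i(a).
\]
This change of coordinates is a PL homeomorphism, with inverse $a=\varphi-r$, $s=r-h_i(\varphi-r)$. In the new coordinates the region $\{s\ge0\}$ is bounded by an essential simple closed curve and contains all points with $r$ large. Adding the circle $\R/\Z\times\{\infty\}$ turns it into a closed annulus. On this region the parametrization of $\Psi(J_i\times[0,\infty))$ takes the form
\[
(\varphi,r)\longmapsto\Big(\rho\big(y_i(\varphi-r),\,r-h_i(\varphi-r)\big),\ \varphi\Big).
\]
The function $h_i$ is bounded, so the first coordinate tends to $0$ uniformly as $r\to\infty$. The map therefore extends continuously by $(\varphi,\infty)\mapsto(0,\varphi)$. The extension is a continuous bijection from a closed annulus onto $Z_i$, which proves the claim.

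Any two of the annuli $Z_i$ meet exactly in $c_0$, and the oriented circles $J_i$ and $c_0$ are homologous in $Z_i$. Hence there is a homeomorphism $T\times S^1\to Z_1\cup Z_2\cup Z_3$ which takes $c$ to $c_0$ and agrees with the three attaching maps. This is the required extension.
\end{proof}

\section{An obstruction to PL embedding}\label{sec:obstruction}

In Section~\ref{sub:rational} we introduce a rationality condition on three-strand links and check it for closures of string links. Section~\ref{sub:compare} shows that $J$ satisfies this condition whenever $K_J$ has a PL embedding.

\subsection{Rationality for closures of string links}\label{sub:rational}

Consider the subfield
\[
\cE=\bigcup_{m\ge1}\C(e^{x/m})\subset F.
\]

\begin{definition}
A character $\chi$ of $E_J$ is \emph{balanced} if $\chi(\mu_1)=\chi(\mu_2)=e^{qx}$ for some non-zero $q\in\Q$. We say that $J$ \emph{has rational resonance} if every balanced resonant character of $E_J$ takes all its values in $\cE$.
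\end{definition}

The next lemma is a form of the rationality of the Gassner representation \cite{KLW}. We include the short proof.

\begin{lemma}\label{lem:string}
Suppose that some PL $2$-sphere in $M$ meets each component of a three-strand link $J$ transversely in exactly one point. Then $J$ has rational resonance.
\end{lemma}

\begin{proof}
The sphere is non-separating, and we may assume that it meets $E_J$ in a pair of pants $\Pi$. Cutting $E_J$ along $\Pi$ gives the exterior $X$ of three arcs joining the two ends of $S^2\times I$. By the Mayer--Vietoris sequence, both inclusions $i_\pm\colon\Pi\to X$ are integral homology equivalences.

Let $\chi$ be balanced and put $\tau=\chi(\mu_1)$. On $X$ the values of $\chi$ are powers of $\tau$, so there the local system is defined over the field $L=\C(\tau)\subset\cE$. The twisted chain complexes of the pairs $(X,i_\pm\Pi)$ come from finite free complexes over $\C[\tau^{\pm1}]$ which are acyclic at $\tau=1$. They are therefore acyclic over $L$. Since $\tau\ne1$ and $\Pi$ has Euler characteristic $-1$, we have $H_0(\Pi;L)=0$ and $\dim_LH_1(\Pi;L)=1$. In bases defined over $L$, the maps $i_\pm$ thus act on $H_1$ as multiplication by non-zero elements $l_\pm\in L$.

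Let $\lambda$ be a loop crossing $\Pi$ once. The local system on $E_J$ is recovered by gluing the two ends of $X$, using $\chi(\lambda)^{\pm1}$ times an isomorphism defined over $L$. This gives an exact sequence
\[
H_1(\Pi;F^\chi)\xrightarrow{\ l_+-\chi(\lambda)^{\pm1}l_-\ }H_1(X;F^\chi)\longrightarrow H_1(E_J;F^\chi)\longrightarrow0 .
\]
If $\chi$ is resonant, the first map is zero by Lemma~\ref{lem:transfer}(1), so $\chi(\lambda)\in L$. The meridians and $\lambda$ generate $H_1(E_J;\Z)$, hence all values of $\chi$ lie in $L$.
\end{proof}

\subsection{Comparing the two links}\label{sub:compare}

\begin{theorem}\label{thm:obstruction}
Let $f\colon K_J\to S^4$ be a topological embedding. Suppose that $f$ is PL near $c$, with respect to some PL manifold structure on an open neighborhood $U$ of $f(c)$. Then $J$ has rational resonance.
\end{theorem}

\begin{proof}
Put $Y=S^4\setminus f(A)$, with $A$ and $B$ as in Notation~\ref{not:AB}. The space $Y$ contains $f(B)$. We will find a second link exterior in $Y$, and compare both with $Y$ by means of Lemma~\ref{lem:transfer}.

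\smallskip
{\bf Step 1: the homology of the complement.}
Three disks with a common boundary are homotopy equivalent to $S^2\vee S^2$. The complex $A$ is obtained from them by identifying their three centers and wedging on $S$. So $A$ is homotopy equivalent to a wedge of two circles and three $2$-spheres, and $H_2(A;\Z)$ has the basis
\[
\Sigma_1=D_1-D_3,\qquad \Sigma_2=D_2-D_3,\qquad \Sigma_0=S .
\]
Alexander duality holds for topologically embedded polyhedra. It shows that $Y$ is connected, that
\begin{equation}\label{eq:H2}
\dim H_2(Y;\Q)=2,
\end{equation}
and that the linking classes $\alpha_i=\lk(-,f(\Sigma_i))$ form a basis of $H^1(Y;\Q)$. We use $(\alpha_1,\alpha_2,\alpha_0)$ as coordinates on $H_1(Y;\Q)$, and suppress $f$ when writing homology classes.

\smallskip
{\bf Step 2: the linking numbers of $B$.}
The meridian $\mu_i$ bounds a $2$-chain in $\sk^2(\nu_i\times\{0\})\subset K_J$. This chain misses $S$ and the disks $D_j$ with $j\ne i$. Hence $\mu_1=(a,0,0)$ and $\mu_2=(0,a',0)$ for some integers $a,a'$. For the same reason $\mu_3$ has zero linking number with $D_1-D_2$, so \eqref{eq:meridians} gives $a=a'$.

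Apply Lemma~\ref{lem:odd} to $G_1$ and the cycle $\Sigma_1$. The circle $\partial[123]\subset G_1$ is joined to $\mu_1$ by an annulus in $\Delta_1$ which misses $\Sigma_1$. Therefore $a$ is odd. The same argument with $G_0$, $\Delta_0$ and $S$ shows that $b=\alpha_0(\lambda)$ is odd. In summary,
\begin{equation}\label{eq:Bcoords}
\mu_1=(a,0,0),\qquad\mu_2=(0,a,0),\qquad\lambda=(*,*,b),\qquad ab\ne0 .
\end{equation}
In particular $H_1(B;\Q)\to H_1(Y;\Q)$ is bijective.

The loop $\lambda$ is homologous to $J_1\times\{0\}$ in $\sk^2(M\times\{0\})$, and $J_1\times\{0\}$ is homologous to $c$ in $D_1\setminus\{o\}$. Both homologies miss $S$, so
\begin{equation}\label{eq:cS}
\lk(f(c),f(S))=b .
\end{equation}

\smallskip
{\bf Step 3: the link around the triple line.}
This is the only step which uses the PL hypothesis. Shrink $U$ so that $f^{-1}(U)$ lies in a small neighborhood of $c$ in $T\times S^1$ on which $f$ is PL. Then $f(K_J)\cap U$ is a closed subpolyhedron of $U$. Triangulate $U$ so that this subpolyhedron and $f(c)$ are subcomplexes, and let $N$ be the second derived neighborhood of $f(c)$; see \cite[Chapter 3]{RS}.

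Since $U$ is orientable, $N\cong D^3\times S^1$ and $\partial N\cong M$. The set $f^{-1}(N)$ is a regular neighborhood of $c$ in $T\times S^1$. So $J'=\partial N\cap f(A)$ consists of three circles $J_i'\subset f(D_i)$, each parallel to $f(c)$, and $J'$ is a three-strand link. An edge of $f(c)$ lies in exactly one triangle of each $f(D_i)$. Hence the $3$-cell dual to this edge meets $\partial N$ in a $2$-sphere which crosses each $J_i'$ transversely once. By Lemma~\ref{lem:string}, $J'$ has rational resonance.

The exterior $E_{J'}\subset\partial N$ lies in $Y$. Its meridian $\mu_i'$ bounds a disk which meets $f(A)$ transversely in a single point of $f(D_i)$. A degree one loop $\lambda'\subset E_{J'}$ is homologous to $f(c)$ in $N$, and $N$ misses $f(S)$. Using \eqref{eq:cS} we obtain
\begin{equation}\label{eq:Pcoords}
\mu_1'=(\varepsilon,0,0),\qquad\mu_2'=(0,\varepsilon,0),\qquad\lambda'=(*,*,b),\qquad\varepsilon=\pm1 .
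\end{equation}
The two signs agree for the reason that gave $a=a'$ in Step 2. In particular $H_1(E_{J'};\Q)\to H_1(Y;\Q)$ is bijective.

\smallskip
{\bf Step 4: products of linking classes on tori.}
This is the calculation of \cite[Section 6]{AK}. The first homology of the torus $\partial\nu_j\subset B$ has a basis consisting of $\mu_j$ and a longitude $l_j$. The class $l_j-\lambda$ is a combination of meridians, so $\alpha_0(l_j)=b$. For $i,j\in\{1,2\}$ we get
\[
\langle\alpha_i\smile\alpha_0,[\partial\nu_j]\rangle=\pm\big(\alpha_i(\mu_j)\,\alpha_0(l_j)-\alpha_i(l_j)\,\alpha_0(\mu_j)\big)=
\begin{cases}\pm ab,& i=j,\\ 0,& i\ne j.\end{cases}
\]
The tori $\partial\nu_1$ and $\partial\nu_2$ are therefore linearly independent in $H_2(Y;\Q)$, and by \eqref{eq:H2} they span it. The same computation, with \eqref{eq:Pcoords} in place of \eqref{eq:Bcoords}, applies to the boundary tori of $E_{J'}$. So both maps
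\[
B\longrightarrow Y\longleftarrow E_{J'}
\]
satisfy the hypotheses of Lemma~\ref{lem:transfer}(2).

\smallskip
{\bf Step 5: transferring a character.}
Let $\chi$ be a balanced resonant character of $E_J$, with $\chi(\mu_1)=e^{qx}$. It is also a resonant character of $B$. By Lemma~\ref{lem:transfer}(2), it is the pullback of a resonant character $\chi_Y$ of $Y$, and the restriction $\chi'$ of $\chi_Y$ to $E_{J'}$ is resonant.

By \eqref{eq:Bcoords}, $\chi_Y$ takes the value $e^{qx/a}$ on both $(1,0,0)$ and $(0,1,0)$. Then \eqref{eq:Pcoords} shows that $\chi'$ is balanced, so $\chi'(\lambda')\in\cE$ by Step 3. Finally, $\lambda-\lambda'=(n_1,n_2,0)$ for some integers $n_1,n_2$, and hence
\[
\chi(\lambda)=\chi'(\lambda')\,e^{(n_1+n_2)qx/a}\in\cE .
\]
Since $\mu_1,\mu_2,\lambda$ generate $H_1(E_J;\Z)$, all values of $\chi$ lie in $\cE$.
\end{proof}

\section{A link for which the obstruction does not vanish}\label{sec:example}

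We obtain the link from three vertical circles by surgery on an unknot, as in Levine's realization of knot polynomials \cite{Levine}. We then find a resonant character and show that it has a value outside $\cE$. The construction is $3$-dimensional, so we may describe it in the smooth category.

\subsection{The link}

Write $S^2=\R^2\cup\{\infty\}$ and put $p_1=(\frac52,0)$, $p_2=(\frac32,0)$, $p_3=\infty$. Let $\Pi$ be the complement of small open disks around these points. The link $J^0=\{p_1,p_2,p_3\}\times S^1$ has exterior $\Pi\times S^1$. Define a homomorphism $\psi$ from $H_1(\Pi\times S^1;\Z)$ to the free abelian group on $t$ and $u$ by
\[
\psi(\mu_1)=\psi(\mu_2)=t,\qquad\psi(\mathrm{pt}\times S^1)=u .
\]

Choose a smooth function $h\colon[0,4]\to\R$ such that
\[
h(0)=h(4)=0,\qquad h(1)=\tfrac12,\qquad h(s)=\tfrac32\ \text{ for }s\in[\tfrac74,\tfrac{13}4].
\]
Consider the two arcs
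\[
\eta_+(s)=\big((s,\sin\pi s),\,h(s)\big),\qquad\eta_-(s)=\big((s,-\sin\pi s),\,0\big),\qquad 0\le s\le4,
\]
where the last coordinate is taken modulo $1$. Let $\eta\subset\Pi\times S^1$ be the closed curve which goes out along $\eta_+$ and returns along $\eta_-$, with its two corners rounded.

The projection of $\eta$ to the plane is a chain of four lobes, with crossings at $s=1,2,3$. At the crossings $h(s)\notin\Z$, so $\eta$ is a knot. It winds $+1$ times around $p_2$ and $-1$ times around $p_1$, and has degree zero over $S^1$. Hence $\psi(\eta)=1$. Let $\eta'$ be the horizontal (blackboard) push-off of $\eta$.

\begin{lemma}\label{lem:unknot}
In $M$, the knot $\eta$ is unknotted in a $3$-ball, and $\eta'$ defines the framing $\pm1$.
\end{lemma}

\begin{proof}
Deform the function $\sin\pi s$, within the interval $[\frac74,\frac{13}4]$, to a function which is negative on all of $(1,4)$. Over that interval the two arcs have the distinct heights $\frac12$ and $0$ in $\R/\Z$. So this is an isotopy of $\eta$ in $M$, and it carries the horizontal framing along. Only the crossing at $s=1$ remains. Now deform $h$, keeping its values at $0,1,4$ fixed, to a function with values in $[0,\frac12]$. The result is a knot in $\R^2\times[0,\frac12]$ given by a one-crossing diagram with its blackboard framing.
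\end{proof}

By the lemma, surgery on $\eta$ with the framing $\eta'$ replaces a ball in $M$ with a ball. Identify the result with $M$ by a homeomorphism which is the identity outside this ball, and let $J$ be the image of $J^0$. The homology class of a loop is determined by its class relative to the ball, so $J$ is a three-strand link.

Let $X$ be the exterior of $\eta$ in $\Pi\times S^1$, with $\eta'$ on its boundary. Then $E_J$ is obtained from $X$ by attaching a $2$-cell along $\eta'$ and a $3$-cell. Since $\psi(\eta')=1$, the restriction of $\psi$ to $X$ extends over $E_J$.

\subsection{The resonance curve}

Put
\[
P(t,u)=u^3t^2-(u+1)^2(u-1)\,t-1 .
\]
We have $P(1,u)=-u(u-1)$, which has a simple root at $u=1$. So there is a unique $w\in1+xR$ with $P(e^x,w)=0$. Note that $w\ne1$, because $P(t,1)=t^2-1$. Let $\chi$ be the balanced character of $E_J$ obtained from $\psi$ by setting $t=e^x$ and $u=w$.

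\begin{lemma}\label{lem:resonant}
The character $\chi$ is resonant.
\end{lemma}

\begin{proof}
The $\Z^2$-cover of $\Pi\times S^1$ determined by $\psi$ is $\widetilde\Pi\times\R$, where $u$ acts by the unit translation of $\R$. Let $\widetilde X$ be the preimage of $X$. Fix a lift $\widetilde\eta$ of $\eta$, the adjacent lift $\widetilde\eta'$ of $\eta'$, and a small meridian $\widetilde m$ of $\widetilde\eta$ away from the crossings.

Let $Z$ be the singular annulus swept out by translating $\widetilde\eta$ upwards by one unit. Its boundary is $\pm(u-1)\widetilde\eta$, which lies outside $\widetilde X$. Hence the formula
\[
I(\gamma)=\sum_{g\in\langle t,u\rangle}(\gamma\cdot gZ)\,g
\]
defines a $\Z[t^{\pm1},u^{\pm1}]$-linear $1$-cocycle on $\widetilde X$. The meridian crosses $Z$ and $u^{-1}Z$ once each, with opposite signs. Thus
\begin{equation}\label{eq:Im}
I(\widetilde m)=\pm(1-u^{-1}).
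\end{equation}

The annuli $gZ$ are vertical, so $\widetilde\eta'$ meets them only near the three crossings. At the crossing $s=i$, the $\widetilde\Pi$-coordinate of $\widetilde\eta_+(i)$ is $t^{k_i}$ times that of $\widetilde\eta_-(i)$. Here $k_i$ is the total winding number around $p_1$ and $p_2$ of the part of the projected curve with $s\le i$. Let $j_i=\lfloor h(i)\rfloor$. Then
\[
(k_1,j_1)=(0,0),\qquad(k_2,j_2)=(1,1),\qquad(k_3,j_3)=(0,1).
\]
Near the $i$-th crossing, the branch of $\widetilde\eta'$ parallel to $\widetilde\eta_+$ meets $gZ$ exactly for $g=t^{k_i}u^{j_i}$. The branch parallel to $\widetilde\eta_-$ meets $gZ$ exactly for $g=t^{-k_i}u^{-j_i-1}$. The sign of each intersection is given by the orientation of the ordered pair of projected tangent vectors. So the two signs at a crossing are opposite, and they alternate from one crossing to the next. We obtain
\begin{equation}\label{eq:Ieta}
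\pm I(\widetilde\eta')=(1-u^{-1})-(tu-t^{-1}u^{-2})+(u-u^{-2})=-t^{-1}u^{-2}P(t,u).
\end{equation}

After setting $t=e^x$ and $u=w$, the cocycle $I$ gives an $F$-linear map $H_1(X;F^\chi)\to F$. This map is non-zero by \eqref{eq:Im}, since $w\ne1$, and it vanishes on $\eta'$ by \eqref{eq:Ieta}. It therefore descends to a non-zero map on
\[
H_1(E_J;F^\chi)=H_1(X;F^\chi)/\langle\eta'\rangle .
\]
Lemma~\ref{lem:transfer}(1) completes the proof.
\end{proof}

\begin{lemma}\label{lem:genus}
The series $w$ does not belong to $\cE$.
\end{lemma}

\begin{proof}
Suppose that $w\in\C(z)$, where $z=e^{x/m}$. The element $t=z^m$ is transcendental over $\C$ and $P(t,w)=0$, so $w$ is not constant. Put $v=2w^3t-(w+1)^2(w-1)\in\C(z)$. Completing the square in $P(t,w)=0$ gives
\[
v^2=D(w),\qquad\text{where}\quad D(u)=(u+1)^4(u-1)^2+4u^3 .
\]
We have $D(u)=u^3g(u+u^{-1})$ with $g(s)=(s+2)^2(s-2)+4$. The critical points of $g$ are $-2$ and $\frac23$, and its values there are $4$ and $-\frac{148}{27}$. Also $g(2)=4$. So $g$ has three distinct roots, none equal to $\pm2$, and $D$ has six distinct roots. The curve $v^2=D(u)$ therefore has genus two. But $z\mapsto(w(z),v(z))$ is a non-constant rational map from the projective line to this curve, which is impossible.
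\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=K_J$ for the link $J$ constructed above. Statement (1) is Proposition~\ref{prop:top}. By Lemmas~\ref{lem:resonant} and~\ref{lem:genus}, $E_J$ has a balanced resonant character with a value outside $\cE$, so $J$ does not have rational resonance. Statement (2) now follows from Theorem~\ref{thm:obstruction}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
In view of Theorem~\ref{thm:classical}, it suffices to find for each $d\ge4$ a $(d-2)$-complex which embeds in $\R^d$ topologically but not piecewise linearly. Theorem~\ref{thm:main} gives one for $d=4$. If $L$ is such a complex for $d$, then the cone on $L$ embeds topologically in $\R^{d+1}$. A PL embedding of the cone would restrict, on the link of the cone point, to a PL embedding $L\to S^d$. This embedding is not onto, so $L$ would PL embed in $\R^d$. Hence the cone on $L$ is the required complex for $d+1$.
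\end{proof}

\section{Questions}\label{sec:questions}

We close with three problems that the argument leaves open.

\subsection{Simply connected and acyclic complexes}
The complex $K_J$ has infinite fundamental group. Is there a simply connected example? Acyclic $2$-complexes embed topologically in $\R^4$ by a theorem of Kranjc \cite{Kranjc}. Our obstruction needs non-zero $2$-cycles, so it says nothing about their PL embeddability.

\subsection{The size of the wild set}
The image of the embedding in Proposition~\ref{prop:top} is polyhedral away from a circle. Suppose that a finite $2$-complex has an embedding in $\R^4$ whose image is polyhedral away from finitely many points. Must it have a PL embedding?

\subsection{The series and the tower}
We defined $w$ using the complement of $f(A)$. Can its coefficients be recovered directly from a compatible sequence of points in the tower of \cite{AK}? If so, Theorem~\ref{thm:obstruction} would become a rationality condition which the image of the PL embeddings satisfies in the limit of the tower.

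\end{document}
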